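\documentclass[12pt]{amsart}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{mTheorem}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\theoremstyle{definition}\newtheorem{mydef}[Theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[Theorem]{Remark}

\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\Un}{{\rm U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

\begin{document}

\title{Uniform stability for universal lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper proves that the universal lattices $\SL_n(\Z[x_1,\dots,x_k])$, $n\geq3$, are Ulam stable in the operator norm and uniformly flexibly stable in permutations and in the Hilbert--Schmidt norm, in each case with a linear rate. The same holds for every group between $E_n(R)$ and $\GL_n(R)$ when $R$ is a finitely generated commutative ring. In the operator norm, $R$ may be any commutative ring and the constant depends only on $n$. This extends theorems of Burger, Ozawa and Thom \cite{BOT} and of Becker and Chapman \cite{BC}, which rest on bounded generation, to rings for which bounded generation is unknown or false.
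\end{abstract}

\maketitle

\section*{Introduction}

A map $\varphi$ from a group $\Gamma$ to a group with a bi-invariant metric $d$ is an \emph{$\eps$-homomorphism} if $d(\varphi(gh),\varphi(g)\varphi(h))\leq\eps$ for all $g,h\in\Gamma$. Ulam's stability problem asks when such a map is uniformly close to a homomorphism. For unitary groups with the operator norm, Kazhdan \cite{Kazhdan} gave a positive answer for amenable groups and a negative one for hyperbolic surface groups. The model results for non-amenable groups are the following:

\begin{mTheorem}\cite{BOT,BC}\label{known}
Let $n\geq 3$.
\begin{enumerate}
\item Let $R$ be a ring of $S$-integers in a number field. For every $\delta>0$ there is an $\eps>0$ such that, for all $m$, every $\eps$-homomorphism $\SL_n(R)\to\Un(m)$ in the operator norm is uniformly $\delta$-close to a homomorphism.
\item There is a $C=C(n)$ such that every $\eps$-homomorphism $\SL_n(\Z)\to\Sym(m)$ in the normalized Hamming metric is uniformly $C\eps$-close to an action on $m'$ points, where $m\leq m'\leq(1+C\eps)m$.
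\end{enumerate}
\end{mTheorem}

Both proofs first show that $\varphi$ is close to $1$ on the elementary matrices with entries in some ideal of finite index. They then spread this estimate over a normal subgroup of finite index. Every multiplication costs an error $\eps$, so the second step needs the bounded generation theorems of Carter, Keller and Paige \cite{CK,Morris}.

The natural next examples are Shalom's \emph{universal lattices} $\SL_n(\Z[x_1,\dots,x_k])$ \cite{Shalom}. They have property (T) by work of Shalom and Vaserstein (see \cite{ShalomICM,EJ}), and Mimura \cite{Mimura} has proved rigidity results for their second bounded cohomology. However, it is a long-standing open question whether they are boundedly generated by elementary matrices \cite{Shalom,KN}, and over $\mathbb{C}[x]$ bounded generation is false by a theorem of van der Kallen \cite{vdK}. The cohomological approach to stability of Glebsky, Lubotzky, Monod and Rangarajan \cite{GLMR} avoids bounded generation, but it treats lattices in semisimple groups over local fields. To our knowledge, uniform stability of $\SL_n(R)$ was not known for any finitely generated ring $R$ of Krull dimension at least two.

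In this paper, we settle the stability problem for all finitely generated commutative rings. We write $E_n(R)$ for the group generated by the elementary matrices, and we regard $\Sym(m)$ and $\Un(m)$ as subgroups of $\Sym(m')$ and $\Un(m')$ for $m\leq m'$.

\begin{mTheorem}\label{flexible}
For $n\geq3$ and $k\geq0$ there is a constant $C=C(n,k)$ with the following property. Let $R$ be a commutative ring generated by $k$ elements and let $E_n(R)\leq\Gamma\leq\GL_n(R)$. Then
\begin{enumerate}
\item every $\eps$-homomorphism $\Gamma\to\Sym(m)$ in the normalized Hamming metric is uniformly $C\eps$-close to a homomorphism $\Gamma\to\Sym(m')$ with $m\leq m'\leq(1+C\eps)m$, and
\item every $\eps$-homomorphism $\Gamma\to\Un(m)$ in the normalized Hilbert--Schmidt norm is uniformly $C\eps$-close to a homomorphism $\Gamma\to\Un(m')$ with $m\leq m'\leq(1+C^2\eps^2)m$.
\end{enumerate}
\end{mTheorem}

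In the operator norm the dimension does not have to change, and no hypothesis on the ring is needed:

\begin{mTheorem}\label{operator}
For $n\geq3$ there is a constant $C=C(n)$ with the following property. Let $R$ be any commutative ring and let $E_n(R)\leq\Gamma\leq\GL_n(R)$. Then every $\eps$-homomorphism $\Gamma\to\Un(m)$ in the operator norm is uniformly $C\eps$-close to a homomorphism $\Gamma\to\Un(m)$.
\end{mTheorem}

The first and last steps of our proofs are those of \cite{BOT}. The new ingredient is a substitute for bounded generation: over a polynomial ring, an $\eps$-homomorphism that is close to $1$ on the elementary matrices is close to $1$ everywhere. A quantitative form of Quillen--Suslin patching \cite{Quillen,Suslin} reduces this to a single Mennicke symbol over $D[t]$, with $D$ semi-local. We place this symbol in a family of symbols that is parametrized, additively up to bounded error, by the skew-symmetric integer matrices of some large size. Certain matrices of rank two give symbols of bounded elementary length. Many of them may be needed to express a given matrix, but a random one lies outside any given proper subgroup with probability at least $1/9$. This keeps the errors from accumulating.

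There are five sections. The first one fixes notation and states the results that we quote. The second one contains two lemmas on Mennicke symbols and the probabilistic lemma. In the third one, we treat polynomial rings over semi-local domains, and in the fourth one, we patch the local estimates together. Theorems~\ref{flexible} and~\ref{operator} are deduced in the fifth one.

\section{Definitions}

All rings are commutative with $1$, and $n\geq3$ is fixed throughout. The elementary matrix with entry $a$ in position $(i,j)$, $i\neq j$, is denoted by $e_{ij}(a)$. The \emph{length} of an element of $E_n(R)$ is the least number of elementary matrices whose product it is. For an ideal $I$, the group $E_n(R,I)$ is the normal closure in $E_n(R)$ of the $e_{ij}(a)$ with $a\in I$, and $\GL_n(R,I)$ is the kernel of reduction modulo $I$. We embed $\SL_2(R)$ in the upper left corner of $\SL_n(R)$. The word \emph{bounded} and the symbol $O(\cdot)$ refer to constants that depend only on $n$.

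We need the following results from algebraic K-theory:

\begin{Theorem}\label{Ktheory}
Let $R$ be a ring and $I$ an ideal of $R$.
\begin{enumerate}
\item \cite{Suslin} If $R$ is a polynomial ring over $\Z$ or over a field, then $\SL_n(R)=E_n(R)$.
\item \cite{Suslin} If $u,w$ are rows and $v$ is a column with $uv=1$ and $wv=0$, then $1+vw\in E_n(R)$.
\item \cite{Suslin,Vaserstein} $E_n(R,I)$ is normal in $\GL_n(R)$ and contains $[E_n(R),\GL_n(R,I)]$.
\item \cite{Bak} If $R$ is finitely generated, then $\SL_n(R)/E_n(R)$ is nilpotent.
\end{enumerate}
\end{Theorem}

A statement that holds over all rings can be applied to the universal example and then specialized. This gives bounds that do not depend on the ring:

\begin{Lemma}\label{universal}
There is an $L=L(n)$ such that the following holds for every ring $R$.
\begin{enumerate}
\item The matrices $1+vw$ in Theorem~\ref{Ktheory}(2) have length at most $L$. In particular, so do all $\GL_n(R)$-conjugates of elementary matrices.
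\item For $g\in\SL_n(R)$ there are $\sigma_1,\dots,\sigma_L\in R$ generating the unit ideal such that $g$ has length at most $L$ over each ring $R[1/\sigma_\nu]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
For (1), specialize from the ring generated by the entries of $u,v,w$ subject only to $uv=1$ and $wv=0$. For (2), it suffices to treat the generic matrix over the coordinate ring $\Z[\SL_n]$. It is a product of elementary matrices over every local ring of $\Z[\SL_n]$, and the spectrum of a ring is quasi-compact.
\end{proof}

The three kinds of targets will be handled together.

\begin{mydef}
A \emph{target group} is one of the following compact groups with a bi-invariant metric $d$:
\begin{enumerate}
\item[(op)] $\Un(m)$ with the operator norm,
\item[(HS)] $\Un(m)$ with the norm $\|x\|_2=(\frac1m{\rm tr}(x^*x))^{1/2}$,
\item[(Ham)] $\Sym(m)$ with $d(x,y)=\frac1m\#\{i\mid x(i)\neq y(i)\}$.
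\end{enumerate}
We put $|x|:=d(x,1)$. Let $\varphi$ be a map from a group $\Gamma$ to a target group of degree $m$. A \emph{$\delta$-correction} of $\varphi$ is a homomorphism $\rho$ from $\Gamma$ to the target group of the same kind and of degree $m'\geq m$ such that $d(\varphi(g),\rho(g))\leq\delta$ for all $g$. Here $d$ is computed in degree $m'$, and we require $m'=m$ in case (op), $m'\leq(1+\delta^2)m$ in case (HS) and $m'\leq(1+\delta)m$ in case (Ham).
\end{mydef}

If $\rho$ is a $\delta$-correction of $\varphi$ and $\delta\leq1$, then $m'\leq 2m$, and therefore
\begin{equation}\label{compare}
|\rho(g)|\leq|\varphi(g)|+\delta\quad\text{and}\quad|\varphi(g)|\leq2(|\rho(g)|+\delta).
\end{equation}
From now on, $\eps>0$ and all $\eps$-homomorphisms take values in a target group.

\begin{Theorem}\cite{Kazhdan,DOT,BC}\label{amenable}
There is an absolute constant $c_0\geq1$ such that every $\eps$-homomorphism on an amenable group, assumed countable in case {\rm(HS)}, has a $c_0\eps$-correction.
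\end{Theorem}

\begin{remark}
The three references treat (op), (HS) and (Ham), in this order. For finite groups, case (HS) is due to Gowers and Hatami \cite{GH}. In \cite{DOT}, the matrix $\varphi(g)$ is compared with an $m\times m$ corner of $\rho(g)$. Since $m'-m=O(\eps^2m)$, this affects only the value of $c_0$.
\end{remark}

Target groups have diameter at most $2$, so we may always assume that $\eps$ is small. We write $x\approx y$ for $d(x,y)=O(\eps)$, and only a bounded number of such relations will ever be chained together. Every $\eps$-homomorphism satisfies $\varphi(1)\approx1$, $\varphi(g^{-1})\approx\varphi(g)^{-1}$ and $|\varphi(hgh^{-1})|\leq|\varphi(g)|+4\eps$.

\begin{mydef}
An \emph{$\eps$-null map} on $\SL_n(R)$ is an $\eps$-homomorphism $\psi$ with $|\psi(e_{ij}(a))|\leq\eps$ for all $i\neq j$ and $a\in R$.
\end{mydef}

Multiplying $g$ by a matrix of bounded length changes the value $\psi(g)$ of an $\eps$-null map only by $O(\eps)$.

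\section{Mennicke symbols and skew-symmetric matrices}\label{symbols}

Let $B$ be a ring and $\psi$ an $\eps$-null map on $\SL_n(B)$. For comaximal $a,b\in B$, choose a matrix in $\SL_2(B)$ with first row $(a,b)$ and let $\langle a,b\rangle$ be its image under $\psi$.

\begin{Lemma}\label{mennicke}
One has $\psi(A)\approx\langle a,b\rangle$ for every $A\in\SL_2(B)$ with first row $(a,b)$. Further, for $r\in B$ and $b,b'$ comaximal with $a$,
\begin{equation*}
\langle a,b\rangle\approx\langle b,a\rangle,\qquad
\langle a,b+ra\rangle\approx\langle a,b\rangle,\qquad
\langle a,bb'\rangle\approx\langle a,b\rangle\langle a,b'\rangle,\qquad
\langle a,\pm1\rangle\approx1.
\end{equation*}
\end{Lemma}

\begin{proof}
These are Mennicke's relations, which hold exactly in $\SL_3/E_3$ over every ring \cite[Chapter~VI, \S3]{Lam}. Apply each one over the universal ring generated by $r$ and the entries of the matrices involved. After specializing to $B$, its two sides differ by a matrix of bounded length.
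\end{proof}

The point of the next lemma is that its error does not depend on the exponent. The proof is an argument of Carter and Keller \cite{CK}.

\begin{Lemma}\label{powers}
For comaximal $a,b\in B$ and all $l\geq1$, one has $\langle a^l,b\rangle\approx\langle b^l,a\rangle$.
\end{Lemma}

\begin{proof}
Let $A=\left(\begin{smallmatrix}a&b\\c&*\end{smallmatrix}\right)\in\SL_2(B)$. By the Cayley--Hamilton theorem, $A^l=p+qA$, where $p,q$ are integer polynomials in $\tau={\rm tr}\,A$ with $p^2+\tau pq+q^2=1$. Thus $q$ divides $(p-1)(p+1)$ in the polynomial ring $\Z[\tau]$. By unique factorization, $q=q_1q_2$ with $q_1\mid p-1$ and $q_2\mid p+1$. Hence
\begin{equation*}
\langle p+qa,q\rangle\approx\langle p,q_1\rangle\langle p,q_2\rangle\approx\langle1,q_1\rangle\langle-1,q_2\rangle\approx1.
\end{equation*}
The first row of $A^l$ is $(p+qa,qb)$, and $p+qa\equiv a^l\bmod b$ because $A$ is triangular modulo $b$. This gives
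\begin{equation*}
\psi(A^l)\approx\langle p+qa,q\rangle\langle p+qa,b\rangle\approx\langle a^l,b\rangle.
\end{equation*}
The transpose of $A$ is the conjugate of $A^{-1}$ by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, which has bounded length. Applying the last formula to $A$ and to its transpose, we get $\langle a^l,b\rangle\approx\langle a^l,c\rangle^{-1}$. The matrix $Ae_{12}(r)$ has the same first column as $A$, so $\langle a^l,b+ra\rangle\approx\langle a^l,b\rangle$ for all $r\in B$. Together with $a^l\equiv b^l\bmod(b-a)$, this yields
\begin{equation*}
\langle a^l,b\rangle\approx\langle a^l,b-a\rangle\approx\langle b^l,b-a\rangle\approx\langle b^l,-a\rangle\approx\langle b^l,a\rangle.\qedhere
\end{equation*}
\end{proof}

Next, let $J$ be a finite set and $W$ the additive group of skew-symmetric integer $J\times J$ matrices. For disjoint $S,T\subset J$, let $\beta_{S,T}\in W$ have entries $1$ on $S\times T$, entries $-1$ on $T\times S$ and entries $0$ elsewhere.

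\begin{Lemma}\label{test}
Let $\Psi$ be an $\eps$-homomorphism on $W$ with $|\Psi(l\beta_{S,T})|\leq\eps$ for all $l\geq1$ and all disjoint $S,T$. Then $|\Psi(\gamma)|=O(\eps)$ for all $\gamma\in W$, independently of the size of $J$.
\end{Lemma}

\begin{proof}
Choose $\beta=\beta_{S,T}$ at random by putting each index independently into $S$, into $T$ or into neither, with probability $1/3$ each. We claim that $\beta\notin K$ with probability at least $1/9$ for every proper subgroup $K$ of $W$. Indeed, there are $i\neq j$ with $\beta_{\{i\},\{j\}}\notin K$. For disjoint $S,T\subset J\setminus\{i,j\}$ we have
\begin{equation*}
\beta_{S\cup\{i\},T\cup\{j\}}-\beta_{S\cup\{i\},T}-\beta_{S,T\cup\{j\}}+\beta_{S,T}=\beta_{\{i\},\{j\}}.
\end{equation*}
So, however the other indices are placed, one of the nine placements of $i$ and $j$ gives $\beta\notin K$.

Let $\rho$ be a $c_0\eps$-correction of $\Psi$ and put $\eta=(c_0+1)\eps$. Then $|\rho(l\beta)|\leq\eta$ for all $l\geq 1$ and all $\beta$. By \eqref{compare}, it suffices to show $|\rho(\gamma)|=O(\eta)$.

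In case (Ham), apply the claim to the point stabilizers. A point moved by $\rho(W)$ is moved by $\rho(\beta)$ with probability at least $1/9$. So the proportion of such points is at most $9\eta$.

In the other two cases, $\rho$ is a sum of characters $\chi_1,\dots,\chi_{m'}$. For $\zeta\neq1$ on the unit circle, the Ces\`aro mean of $|\zeta^l-1|^2$ is $2$. In case (HS) it follows that, for each $\beta$, the proportion of indices $\nu$ with $\chi_\nu(\beta)\neq1$ is at most $\eta^2/2$. By the claim applied to the kernels, the proportion of non-trivial $\chi_\nu$ is at most $9\eta^2/2$. Hence $|\rho(\gamma)|^2\leq18\eta^2$. In case (op) we may assume $\eta<\sqrt2$. Then $\chi_\nu(\beta)=1$ for all $\nu$ and $\beta$, so $\rho$ is trivial.
\end{proof}

\section{Polynomial rings over semi-local domains}\label{local}

Call a semi-local domain \emph{admissible} if it is local or if all its residue fields at maximal ideals have at least four elements. In this section, $D$ is admissible and $B=D[t]$. A polynomial is \emph{unitary} if its leading coefficient is a unit of $D$. In particular, units of $D$ are unitary, and so are divisors of unitary polynomials. Our aim is the following estimate:

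\begin{Theorem}\label{localthm}
Let $\psi$ be an $\eps$-null map on $\SL_n(B)$, and let $g\in\SL_n(B)$ be a matrix all of whose minors are unitary. Then $|\psi(g)|=O(\eps)$.
\end{Theorem}

Two facts about a unitary polynomial $F$ will be used repeatedly. The ring $B/F$ is finite over $D$, and hence semi-local or zero. Also, every class $x\bmod F$ contains unitary polynomials $x+t^NF$ of arbitrarily large degree.

\subsection{Networks}

\begin{mydef}
A \emph{network} consists of a finite family $(f_i)_{i\in J}$ of unitary polynomials, called its \emph{nodes}, and a skew-symmetric integer matrix $\gamma=(\gamma_{ij})$ such that $f_i$ and $f_j$ are comaximal whenever $\gamma_{ij}\neq0$. Its \emph{residue} at the node $f_i$ is
\begin{equation*}
\prod_{j:\ \gamma_{ij}\neq0}f_j^{\gamma_{ij}}\in(B/f_i)^*.
\end{equation*}
The network \emph{represents} the pair $(a,b)$ if it has a distinguished node $f_0=a$ with residue $b\bmod a$, and all its other residues are $1$.
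\end{mydef}

\emph{Adding the edge $f_i\wedge f_j$} means increasing $\gamma_{ij}$ and decreasing $\gamma_{ji}$ by one. This multiplies the residue at $f_i$ by $f_j$ and the residue at $f_j$ by $f_i^{-1}$. A node $f'f''$ can be \emph{split} into two nodes $f'$ and $f''$, each with the edges of $f'f''$. Two nodes given by the same non-constant polynomial are not joined by an edge, and they can be \emph{merged} by adding their rows and columns. Applied to nodes of residue $1$, both operations produce nodes of residue $1$ and change no other residue.

\begin{Lemma}\label{exists}
If $a$ is unitary and $b$ is comaximal with $a$, then some network represents $(a,b)$.
\end{Lemma}

\begin{proof}
We start with two observations.
\begin{enumerate}
\item[(i)] For fixed $a$, the classes $b$ for which $(a,b)$ is represented form a subgroup of $(B/a)^*$. Indeed, we can negate $\gamma$, and we can glue two networks at their distinguished nodes.
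\item[(ii)] If $a,b$ are unitary and comaximal and $(b,a)$ is represented, then so is $(a,b)$. Indeed, add a new distinguished node $a$ and the edge $a\wedge b$.
\end{enumerate}
We use induction on $r=\deg a$. There is nothing to prove for $r=0$. For $r\geq 1$, (ii) and the induction hypothesis settle the case where $b$ is unitary of degree less than $r$. This covers $r=1$, so let $r\geq2$.

Suppose first that all residue fields of $D$ have at least four elements. For $x\in B/a$, let $\lambda(x)\in D$ be the coefficient of $t^{r-1}$ in the representative of degree less than $r$. By (i), it suffices to find a unit $x$ of $B/a$ such that $\lambda(x)$ and $\lambda(bx)$ are units. By the Chinese remainder theorem, this can be done modulo each maximal ideal of $D$ separately. There, $B/a$ becomes a finite product of local algebras over a field, and $\lambda(x)$ and $\lambda(bx)$ become non-zero linear forms. Start with $x=1$. Change one coordinate of the product to make the first form non-zero. Then change one coordinate to make the second form non-zero while the first stays non-zero. Each time we also keep $x$ a unit. This excludes at most three proper affine subspaces, which cannot cover a vector space over a field with at least four elements.

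Now suppose that $D$ is local with maximal ideal $\m$, and assume $\deg b<r$. If $a(0)$ is a unit, then $t$ is a unit modulo $a$. Let $j$ be the degree of $b$ modulo $\m$. The remainder of $t^{r-1-j}b$ modulo $a$ is unitary of degree $r-1$, and we are done by (i). If $a(0)\in\m$, then $b(0)$ is a unit. So $a+b$ is unitary of degree $r$ and its constant term is a unit. By the case just treated, $(a+b,a)$ is represented. By (ii), so is $(a,a+b)$, and hence $(a,b)$.
\end{proof}

\subsection{Moving the nodes into general position}

If $D$ is local with residue field $\mathbb{F}_p$ for $p=2$ or $3$, put $\Pi=\{t,t-1,\dots,t-(p-1)\}$. Otherwise put $\Pi=\emptyset$. The members of $\Pi$ are pairwise comaximal, and each $\pi\in\Pi$ lies in exactly one maximal ideal $\m_\pi$ of $B$. We call the remaining maximal ideals that contain a unitary polynomial \emph{ordinary}. They lie over maximal ideals of $D$, so their residue fields have at least four elements.

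\begin{Proposition}\label{general}
Let $a$ be unitary and comaximal with $b$ and with every member of $\Pi$. Then $(a,b)$ is represented by a network whose nodes are pairwise comaximal.
\end{Proposition}

\begin{proof}
Start with a network from Lemma~\ref{exists}, and call its non-constant nodes other than the distinguished one \emph{old}. Add the members of $\Pi$ as new nodes without edges. The nodes that are not old are now pairwise comaximal. We remove one old node $f$ in two moves, keeping this property and still representing $(a,b)$. Repeating this proves the proposition.

In each move, $F$ denotes the product of all current nodes. We will impose congruences modulo the ordinary ideals containing $F$ and modulo the ideals $(\pi^2)$, $\pi\in\Pi$. These ideals are pairwise comaximal and contain $F^2$, so the congruences have unitary solutions of arbitrarily large degree.

\emph{First move.} Choose a unitary $u$ of large degree such that $u\equiv\pi\bmod\pi^2$ for all $\pi\in\Pi$, and such that neither $u$ nor $1-fu$ lies in an ordinary ideal containing $F$. Add the nodes $u$ and $1-fu$ and the edges $f\wedge(1-fu)$ and $u\wedge(1-fu)$. No existing residue changes, and the two new residues are $1$. The node $1-fu$ is comaximal with $Fu$. Further, $u=u'\prod_{\pi\in\Pi}\pi$ with $u'$ comaximal with $F$. Split $u$ accordingly and merge each factor $\pi$ with the added node $\pi$.

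\emph{Second move.} Let $(\gamma_j)_j$ be the row of $\gamma$ belonging to $f$, and put
\begin{equation*}
f^+=\prod_{\gamma_j>0}f_j^{\gamma_j},\qquad f^-=\prod_{\gamma_j<0}f_j^{-\gamma_j}.
\end{equation*}
Both are comaximal with $f$. The residue at $f$ is $1$, so $f^-=f^++fq$ for some $q\in B$. By the first move, $\deg f^+>\deg f^-$, and so $q$ is unitary. For a unitary $x$ of large degree, the polynomials
\begin{equation*}
y=1-xq,\qquad z=f+xf^+
\end{equation*}
are therefore unitary. They satisfy
\begin{equation}\label{moveid}
z=fy+xf^-,\qquad f^-=f^+y+qz.
\end{equation}
We choose $x$ subject to the following conditions.
\begin{enumerate}
\item[(a)] None of $x,y,z$ lies in an ordinary ideal containing $F$. Modulo each such ideal, this excludes at most three values of $x$.
\item[(b)] If $f\notin\m_\pi$, then $x\equiv\pi\bmod\pi^2$. In this case $y,z\notin\m_\pi$.
\item[(c)] If $f,q\in\m_\pi$, then $x\equiv1\bmod\pi^2$. In this case $x,y,z\notin\m_\pi$.
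\item[(d)] If $f\in\m_\pi$ and $q\notin\m_\pi$, then $xq\equiv1-\pi\bmod\pi^2$. This is solvable because $B/\pi^2$ is local. In this case $y\equiv\pi\bmod\pi^2$ and $x,z\notin\m_\pi$.
\end{enumerate}
Delete $f$ and its edges. Add the nodes $x,y,z$ and the edges
\begin{equation*}
\sum_j\gamma_j\,(z\wedge f_j)\;+\;z\wedge y\;+\;y\wedge x\;+\sum_{\gamma_j<0}(-\gamma_j)\,(y\wedge f_j).
\end{equation*}

We check that the result is a network. Clearly $x$ and $y$ are comaximal. By (a)--(d), $z$ is comaximal with $F$. The ideal $(x,z)$ contains $f$, and the ideal $(y,z)$ contains $f^-$ by \eqref{moveid}. Hence $z$ is comaximal with $x$ and $y$ as well. Finally, a maximal ideal containing $y$ and $F$ arises only in case (d). It then contains $f$, so it contains no $f_j$ with $\gamma_j\neq0$.

The residues at $z$, $y$ and $x$ are $f^+y/f^-$, $xf^-/z$ and $1/y$. All three are $1$, by \eqref{moveid} and the definition of $y$. If $\gamma_j>0$, the factor $f^{-\gamma_j}$ in the residue at $f_j$ is replaced by $z^{-\gamma_j}$, and $z\equiv f\bmod f^+$. If $\gamma_j<0$, it is replaced by $(z/y)^{-\gamma_j}$, and $z\equiv fy\bmod f^-$. So the network still represents $(a,b)$.

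By (a)--(d), each of $x,y,z$ is a product of distinct members of $\Pi$ and a polynomial comaximal with $F$. After splitting and merging as in the first move, the nodes that are not old are again pairwise comaximal.
\end{proof}

\begin{remark}
A network is a formal sum of Steinberg symbols $\{f_i,f_j\}$, and its residues are the tame symbols. From this point of view, Lemma~\ref{exists} is a variant of the inductions on degree in \cite{BT,Suslin}, and the second move is the addition rule for Dennis--Stein symbols \cite{DS}. No result about $K_2$ is needed here.
\end{remark}

\subsection{Bounding a null map}

\begin{Proposition}\label{symbolsmall}
Let $\psi$ be an $\eps$-null map on $\SL_n(B)$. If $a$ is unitary and comaximal with $b$, then $\langle a,b\rangle\approx1$.
\end{Proposition}

\begin{proof}
We can choose a unitary $b'\equiv b\bmod a$ outside all the ideals $\m_\pi$. Replacing $(a,b)$ by $(b',a)$, we may assume that Proposition~\ref{general} applies. Let $(f_i)_{i\in J}$ and $\gamma^0$ be the network that it provides, and put $F=\prod_if_i$. The nodes are pairwise comaximal, so there is a homomorphism
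\begin{equation*}
\partial:W\to(B/F)^*,\qquad\partial\gamma\equiv\prod_{j\neq i}f_j^{\gamma_{ij}}\bmod f_i\quad(i\in J).
\end{equation*}
Choose a representative in $B$ for each $\partial\gamma$ and put $\Psi(\gamma)=\langle F,\partial\gamma\rangle$. By Lemma~\ref{mennicke}, $\Psi$ is an $O(\eps)$-homomorphism.

Let $S,T\subset J$ be disjoint and $l\geq1$. Write $F=f_Sf_Th$, where $f_S=\prod_{i\in S}f_i$ and $f_T=\prod_{i\in T}f_i$. The element $v=\partial(l\beta_{S,T})$ is congruent to $f_T^l$ modulo $f_S$, to $f_S^{-l}$ modulo $f_T$ and to $1$ modulo $h$. Lemmas~\ref{mennicke} and~\ref{powers} give
\begin{equation*}
\Psi(l\beta_{S,T})\approx\langle f_S,v\rangle\langle f_T,v\rangle\langle h,v\rangle
\approx\langle f_T^l,f_S\rangle\langle f_S^l,f_T\rangle^{-1}\approx1.
\end{equation*}
Lemma~\ref{test} now shows $\Psi(\gamma^0)\approx1$. On the other hand, $\Psi(\gamma^0)\approx\langle a,b\rangle\langle F/a,1\rangle\approx\langle a,b\rangle$.
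\end{proof}

With this in hand, we prove Theorem~\ref{localthm}:

\begin{proof}
Call $g\in\SL_r(B)$ \emph{good} if, for every $j$, all minors formed from the first $j$ rows and from $j$ columns including the first one are unitary. We show by induction on $r$, $2\leq r\leq n$, that $\psi(1_{n-r}\oplus g)\approx1$ for every good $g$. For $r=2$ this is Proposition~\ref{symbolsmall}, up to conjugation.

Let $r\geq3$ and let $(a_1,\dots,a_r)$ be the first row of $g$. Since $B/a_1$ is semi-local or zero, there are $\kappa_3,\dots,\kappa_r$ such that $a_2+\sum_{i\geq3}\kappa_ia_i$ is a unit modulo $a_1$. Only the classes of the $\kappa_i$ modulo $a_1$ matter. For $i=3,\dots,r$ in turn, we choose $\kappa_i$ unitary of large degree and add $\kappa_i$ times the $i$-th column to the second one. Each minor $\Delta$ in the definition of goodness either stays fixed or becomes $\Delta\pm\kappa_i\Delta'$, where $\Delta'$ is another such minor. So the matrix stays good, and we may assume that $a_1$ and $a_2$ are comaximal.

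Choose $A\in\SL_2(B)$ with first row $(a_1,a_2)$. The first row of $g(A^{-1}\oplus1_{r-2})$ is $(1,0,a_3,\dots,a_r)$. Subtracting multiples of the first column and of the first row turns this matrix into $1\oplus g'$. None of these operations changes a minor formed from the first $j$ rows and from columns including the first two. Hence $g'$ is good. We have used a bounded number of elementary matrices and one block $A$, and $\psi(A)\approx1$ by Proposition~\ref{symbolsmall}. The induction hypothesis for $g'$ completes the proof.
\end{proof}

\section{Patching over Noetherian domains}\label{patching}

This section is devoted to our substitute for bounded generation:

\begin{Theorem}\label{global}
Let $P$ be a Noetherian domain of finite Krull dimension, and suppose that the number $\tau$ of its ideals of index $2$ or $3$ is finite. Then every $\eps$-null map $\psi$ on $\SL_n(P)$ satisfies
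\begin{equation*}
|\psi(g)|=O\big((\dim P+\tau+1)\eps\big)\quad\text{for all }g\in E_n(P).
\end{equation*}
\end{Theorem}

In the preparatory statements, $P$ may be any domain. First, we join $g$ to the identity by a path to which Theorem~\ref{localthm} applies.

\begin{Lemma}\label{path}
For $g\in E_n(P)$ there is an $h\in\SL_n(P[t])$ with $h(0)=1$ and $h(1)=g$, all of whose minors have leading coefficient $\pm1$.
\end{Lemma}

\begin{proof}
Write $g=\prod_{\nu=1}^Ne_{i_\nu j_\nu}(a_\nu)$ and put $G=\prod_{\nu=1}^Ne_{i_\nu j_\nu}(y_\nu)$, with variables $y_\nu$. After appending factors with $a_\nu=0$, we may assume that $G$ specializes to every signed permutation matrix of determinant $1$. Then no minor of $G$ is the zero polynomial.

On each exterior power, $e_{ij}(y)$ acts as $1+yX$, where $X$ sends each standard basis vector to zero or, up to sign, to a standard basis vector. Products of such operators $X$ have the same property. So each minor of $G$ is a sum of distinct square-free monomials with coefficients $\pm1$. Now substitute $y_\nu=t^{2^\nu}-t+a_\nu t$. Distinct square-free monomials become monic polynomials of distinct degrees, and the lemma follows.
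\end{proof}

Next, we control conjugation by matrices with denominators.

\begin{Lemma}\label{denominator}
Let $a,\sigma\in P$ with $\sigma\neq0$, and let $x\in\SL_n(P)$ satisfy $x\equiv1\bmod\sigma^2$. Then $e_{ij}(a/\sigma)\,x\,e_{ij}(-a/\sigma)\,x^{-1}$ lies in $E_n(P)$ and has bounded length.
\end{Lemma}

\begin{proof}
Put $\alpha=a/\sigma$. Let $\mathbf e_1,\dots,\mathbf e_n$ be the standard columns and $E=\mathbf e_i\mathbf e_j^T$. Set $v=x\mathbf e_i$, $w=\mathbf e_j^Tx^{-1}$ and $w_0=v_i\mathbf e_j^T-v_j\mathbf e_i^T$. Then $wv=w_0v=0$ and $w\equiv w_0\bmod\sigma^2$. So the row $w_1=\alpha(w-w_0)$ has entries in $P$, and
\begin{equation*}
x\,e_{ij}(-\alpha)\,x^{-1}=1-\alpha vw=(1-\alpha vw_0)(1-vw_1).
\end{equation*}
The last factor has bounded length by Lemma~\ref{universal}(1). Write $v=\mathbf e_i+\sigma^2y$. Then $vw_0=E+\sigma^2Y$, where the entries of $Y$ are integer polynomials in $\sigma,y_1,\dots,y_n$. Hence
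\begin{equation*}
e_{ij}(\alpha)(1-\alpha vw_0)=1-a\sigma Y-a^2EY.
\end{equation*}
This is a specialization of one fixed matrix in $\SL_n$ of the polynomial ring $\Z[a,\sigma,y_1,\dots,y_n]$. It has bounded length by Theorem~\ref{Ktheory}(1).
\end{proof}

Let $S\subset P\setminus\{0\}$ be a multiplicative set and $D=S^{-1}P$. For $h\in\SL_n(D[t])$ we have $h(X+Y)h(X)^{-1}=1+YM$ with $M$ a matrix over $D[X,Y]$. If $s_h\in S$ is a common denominator of $M$, then
\begin{equation}\label{dilation}
h(z+s_hr)\,h(z)^{-1}\in\SL_n(P)\cap\GL_n(P,rP)\quad\text{for all }z,r\in P.
\end{equation}

\begin{Lemma}\label{commutators}
For $g,h\in\SL_n(D[t])$ there is an $s\in S$ with the following property. If $z,z'\in P$ are congruent modulo $s$, then $x=h(z')h(z)^{-1}$ lies in $\SL_n(P)$, and $g(z)\,x\,g(z)^{-1}x^{-1}$ lies in $E_n(P)$ and has bounded length.
\end{Lemma}

\begin{proof}
Apply Lemma~\ref{universal}(2) to $g$. After replacing each $\sigma_\nu$ by a power and multiplying it by an element of $S$, we may assume that $\sigma_\nu\in P[t]$ and that, for $\sigma_\nu\neq0$, the matrix $g$ is a product of $L$ elementary matrices with entries in $\sigma_\nu^{-1}P[t]$. The $\sigma_\nu$ still generate the unit ideal of $D[t]$. So there are $\rho_\nu\in P[t]$ and $s'\in S$ with $\sum_\nu\rho_\nu\sigma_\nu^{2L}=s'$. Put $s=s_hs'$.

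Let $z'=z+sr$. Define $z_0=z$ and $z_\nu=z_{\nu-1}+s_hr\rho_\nu(z)\sigma_\nu(z)^{2L}$, so that $z_L=z'$. Then $x=x_L\cdots x_1$ with $x_\nu=h(z_\nu)h(z_{\nu-1})^{-1}$. By \eqref{dilation}, $x_\nu$ lies in $\SL_n(P)$ and is congruent to $1$ modulo $\sigma_\nu(z)^{2L}$.

If $\sigma_\nu(z)=0$, then $x_\nu=1$. Otherwise $g(z)$ is a product of $L$ elementary matrices with denominator $\sigma_\nu(z)$. Conjugation by one of them lowers the exponent in the congruence by at most $2$, so Lemma~\ref{denominator} can be applied $L$ times in succession. In both cases $g(z)x_\nu g(z)^{-1}=b_\nu x_\nu$ with $b_\nu\in E_n(P)$ of bounded length. Multiply these equations and move the $b_\nu$ to the left, using Lemma~\ref{universal}(1).
\end{proof}

Taking $S=\{1\}$, a constant matrix $g$, a path $h$ from Lemma~\ref{path} and $(z,z')=(0,1)$, we recover a known result of Sivatski and Stepanov \cite{SS} and Stepanov \cite{Stepanov}:

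\begin{Corollary}\label{stepanov}
The commutator of an element of $\SL_n(P)$ and an element of $E_n(P)$ has bounded length.
\end{Corollary}

Lemma~\ref{commutators} also allows us to transport null maps from $P$ to $D[t]$.

\begin{Proposition}\label{transport}
There is a constant $C_1=C_1(n)$ with the following property. Let $\psi$ be an $\eps$-null map on $\SL_n(P)$, let $h$ be as in Lemma~\ref{path}, and suppose that $D=S^{-1}P$ is admissible. Then there is an $s\in S$ such that
\begin{equation}\label{usable}
|\psi(h(z')h(z)^{-1})|\leq C_1\eps\quad\text{for all }z,z'\in P\text{ with }z\equiv z'\bmod s.
\end{equation}
\end{Proposition}

\begin{proof}
Suppose that for every $s\in S$ there are $z_s\equiv z'_s\bmod s$ violating the inequality. Choose an ultrafilter $\omega$ on $S$ that contains all the sets $s_0S$ with $s_0\in S$. For $g\in\SL_n(D[t])$, put $\Delta_s(g)=g(z'_s)g(z_s)^{-1}$. By \eqref{dilation}, this matrix lies in $\SL_n(P)$ for $\omega$-almost all $s$. The target group is compact, so we may define
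\begin{equation*}
\psi'(g)=\lim_\omega\psi(\Delta_s(g)).
\end{equation*}
If $g$ is elementary, then so is $\Delta_s(g)$, and hence $|\psi'(g)|\leq\eps$. For $g,g'\in\SL_n(D[t])$, Lemma~\ref{commutators} shows that for $\omega$-almost all $s$,
\begin{equation*}
\Delta_s(gg')=\Delta_s(g)\cdot g(z_s)\Delta_s(g')g(z_s)^{-1}=\Delta_s(g)\,b_s\,\Delta_s(g')
\end{equation*}
with $b_s\in E_n(P)$ of bounded length. Thus $\psi'$ is an $O(\eps)$-null map on $\SL_n(D[t])$. Theorem~\ref{localthm} gives $|\psi'(h)|\leq C'\eps$ with $C'=C'(n)$. But $|\psi'(h)|\geq C_1\eps$ by the choice of $z_s$ and $z_s'$. This is a contradiction for $C_1=C'+1$.
\end{proof}

We are ready for the proof of Theorem~\ref{global}:

\begin{proof}
Choose $h$ for $g$ as in Lemma~\ref{path}, and call $s\in P$ \emph{usable} if it satisfies \eqref{usable}. Local domains are admissible, so Proposition~\ref{transport} gives a usable element outside each ideal of index $2$ or $3$. Let $\mathfrak a$ be the ideal generated by these $\tau$ elements.

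Suppose that $\mathfrak a\neq P$, and let $\p_1,\dots,\p_j$ be the minimal primes over $\mathfrak a$. None of them has index $2$ or $3$, so the localization of $P$ at the complement of $\p_1\cup\dots\cup\p_j$ is admissible. Hence there is a usable element outside all the $\p_i$. Adding it to $\mathfrak a$ lowers $\dim P/\mathfrak a$ or produces the unit ideal. After at most $\dim P+1$ such steps we have $\mathfrak a=P$.

So $1=\sum_{\nu=1}^Nr_\nu s_\nu$ with usable $s_\nu$ and $N\leq\dim P+\tau+1$. Let $0=z_0,z_1,\dots,z_N=1$ be the partial sums. Then $g=h(1)h(0)^{-1}$ is the product of the $N$ matrices $h(z_\nu)h(z_{\nu-1})^{-1}$, and therefore $|\psi(g)|\leq N(C_1+1)\eps$.
\end{proof}

\section{Level ideals and uniform stability}

We begin by attaching an ideal to an approximate homomorphism, following \cite{BOT}.

\begin{Lemma}\label{level}
Let $R$ be a ring, countable in case {\rm(HS)}, and let $\varphi$ be an $\eps$-homomorphism on $E_n(R)$. Then there is an ideal $I$ of finite index such that $|\varphi(e_{ij}(a))|=O(\eps)$ for all $i\neq j$ and $a\in I$.
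\end{Lemma}

\begin{proof}
Let $\rho$ be a $c_0\eps$-correction of the restriction of $\varphi$ to the nilpotent group generated by $e_{12}(R)$ and $e_{23}(R)$. We view $\rho$ as a finite-dimensional unitary representation. Only finitely many characters $(\lambda,\chi)$ of the abelian normal subgroup $e_{12}(R)\times e_{13}(R)$ occur in $\rho$. The element $e_{23}(b)$ permutes them, by multiplying $\lambda$ with the character $r\mapsto\chi(\pm br)$. So the set $I$ of those $b$ for which $\chi(bR)=1$ for all occurring $\chi$ has finite index in $R$. It is an ideal, and $\rho$ is trivial on $e_{13}(I)$. The lemma follows from \eqref{compare}, because $e_{ij}(a)$ is conjugate in $E_n(R)$ to $e_{13}(\pm a)$.
\end{proof}

Next, we derive a relative form of Theorem~\ref{global}. The proof is a version of the doubling trick, which is used for bounded generation in \cite{Gvozdevsky}.

\begin{Proposition}\label{relative}
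Let $R$ be a ring generated by $k$ elements and $I$ an ideal generated by $l$ elements. Let $\varphi$ be an $\eps$-homomorphism on $E_n(R)$ with $|\varphi(e_{ij}(a))|\leq\eps$ for all $i\neq j$ and $a\in I$. Then $|\varphi(g)|=O(3^{k+l}\eps)$ for all $g\in E_n(R,I)$.
\end{Proposition}

\begin{proof}
Let $P=\Z[X_1,\dots,X_k,Y_1,\dots,Y_l]$, so that $\SL_n(P)=E_n(P)$. Define $p_0,p_1:P\to R$ as follows. Both send the $X_i$ to the generators of $R$. The map $p_0$ sends the $Y_j$ to $0$, and $p_1$ sends them to the generators of $I$. For $g\in\SL_n(P)$, put $\delta(g)=p_1(g)p_0(g)^{-1}$ and $\psi(g)=\varphi(\delta(g))$. We have
\begin{equation}\label{cocycle}
\delta(gh)=\delta(g)\cdot p_0(g)\delta(h)p_0(g)^{-1},
\end{equation}
and $\delta$ maps $e_{ij}(P)$ into $e_{ij}(I)$. So if $b$ has bounded length, then $\delta(b)$ is a product of boundedly many conjugates of elements $e_{ij}(a)$ with $a\in I$, and $\psi(b)\approx1$.

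Let $g,h\in\SL_n(P)$, and let $g_0$ be obtained from $g$ by setting all $Y_j=0$. Then $p_0(g_0)=p_1(g_0)=p_0(g)$. By Corollary~\ref{stepanov}, $g_0hg_0^{-1}=hb$ with $b$ of bounded length. Hence
\begin{equation*}
p_0(g)\delta(h)p_0(g)^{-1}=\delta(g_0hg_0^{-1})=\delta(h)\cdot p_0(h)\delta(b)p_0(h)^{-1}.
\end{equation*}
Together with \eqref{cocycle}, this gives $\psi(gh)\approx\psi(g)\psi(h)$. So $\psi$ is an $O(\eps)$-null map. Here $\dim P=k+l+1$ and $\tau=2^{k+l}+3^{k+l}$, and Theorem~\ref{global} yields $|\psi(g)|=O(3^{k+l}\eps)$ for all $g$.

It remains to see that the image of $\delta$ contains $E_n(R,I)$. An element of this group is a product of conjugates $ue_{ij}(a)u^{-1}$ with $u\in E_n(R)$ and $a\in I$. Along $p_1$, lift each $u$ to $E_n(P)$ and each $a$ to the ideal $(Y_1,\dots,Y_l)$. The resulting product $g$ has $p_0(g)=1$, so $\delta(g)=p_1(g)$ is the given element.
\end{proof}

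\begin{Lemma}\label{quotient}
Let $R$ be a ring, countable in case {\rm(HS)}, let $I$ be an ideal of finite index and let $E_n(R)\leq\Gamma\leq\GL_n(R)$. If an $\eps$-homomorphism $\varphi$ on $\Gamma$ satisfies $|\varphi(g)|\leq\eps$ for all $g\in E_n(R,I)$, then it has an $O(\eps)$-correction.
\end{Lemma}

\begin{proof}
Put $N=E_n(R,I)$. By Theorem~\ref{Ktheory}(3), $N$ is normal in $\Gamma$, and the image of $E_n(R)\cap\GL_n(R,I)$ is a central subgroup of finite index in $E_n(R)/N$. By Theorem~\ref{Ktheory}(4), applied to the finitely generated subrings of $R$, the group $\GL_n(R)/E_n(R)$ is a direct limit of solvable groups. Therefore $\Gamma/N$ is amenable.

Composing $\varphi$ with a set-theoretic section gives a map $\bar\varphi$ on $\Gamma/N$ with $d(\varphi(g),\bar\varphi(gN))\leq2\eps$. This is a $7\eps$-homomorphism. We correct it by Theorem~\ref{amenable} and pull the correction back to $\Gamma$.
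\end{proof}

Theorem~\ref{flexible} follows from these three statements:

\begin{proof}
Let $x_1,\dots,x_k$ generate $R$, let $\varphi$ be an $\eps$-homomorphism on $\Gamma$, and let $I$ be the ideal of Lemma~\ref{level}. As $R/I$ is finite, $I$ contains a positive integer and elements $q_1(x_1),\dots,q_k(x_k)$ for monic integer polynomials $q_i$. These $k+1$ elements generate an ideal $I'\subset I$ that still has finite index. By Proposition~\ref{relative}, $|\varphi(g)|=O(9^k\eps)$ for all $g\in E_n(R,I')$. Lemma~\ref{quotient} provides an $O(9^k\eps)$-correction.
\end{proof}

For Theorem~\ref{operator}, we use in addition that $\Un(m)$ has no small subgroups in the operator norm:

\begin{proof}
Let $I$ be the ideal of Lemma~\ref{level}. Let $g\in E_n(R,I)$, and let $e=ue_{ij}(a)u^{-1}$ with $u\in E_n(R)$ and $a\in I$. We first show that
\begin{equation}\label{powerstep}
\varphi((ge)^l)\approx\varphi(g^l)\quad\text{for all }l\in\Z.
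\end{equation}
Put $g'=u^{-1}gu$, and let $R_0$ be the subring generated by $a$ and the $n^2$ entries of $g'$. The group $E_n(R_0,aR_0)$ is normal in $\GL_n(R_0)$, so it contains $(g')^{-l}(g'e_{ij}(a))^l$. By Proposition~\ref{relative}, applied to $R_0$ and $aR_0$, the value of $\varphi$ on this element is $O(\eps)$-close to $1$. Conjugating by $u$ gives \eqref{powerstep}.

Let $\Sigma$ be the set of all $g\in E_n(R,I)$ with $|\varphi(g^l)|\leq c_0\eps$ for every $l\in\Z$. It contains $1$. Suppose that $g\in\Sigma$ and that $e$ is as above. The $\eps$-homomorphism $l\mapsto\varphi((ge)^l)$ on $\Z$ has a $c_0\eps$-correction $l\mapsto Z^l$, and $\|Z^l-1\|=O(\eps)$ for all $l$ by \eqref{powerstep}. We may assume that this bound is less than $\sqrt2$, since for $\eps$ bounded below the trivial homomorphism proves the theorem. Then all eigenvalues of $Z$ are $1$, so $Z=1$ and $ge\in\Sigma$.

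By induction on the number of factors $e$, we obtain $\Sigma=E_n(R,I)$. Now Lemma~\ref{quotient} applies.
\end{proof}

In all three metrics, the method also covers van der Kallen's groups $\SL_n(\mathbb{C}[x])$, which are not boundedly generated by elementary matrices:

\begin{Corollary}
Let $K$ be an infinite field. Every $\eps$-homomorphism $\varphi$ from $\SL_n(K[x_1,\dots,x_k])$ to a target group satisfies $|\varphi(g)|=O((k+1)\eps)$ for all $g$.
\end{Corollary}

\begin{proof}
Each polynomial lies in a countable subring that contains an infinite field. Such a ring has no proper ideal of finite index, so $\varphi$ is an $O(\eps)$-null map by Lemma~\ref{level}. Apply Theorem~\ref{global} and Theorem~\ref{Ktheory}(1).
\end{proof}

\section*{Closing remarks}

Our results do not decide whether the universal lattices are boundedly generated by elementary matrices. The argument departs from bounded generation in Lemma~\ref{test}. The matrices $\beta_{S,T}$ have rank at most two, so a general element of $W$ is not a sum of boundedly many multiples of them. The same observation shows that Lemma~\ref{test} has no analogue for the normalized rank metric.

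The constant obtained in Theorem~\ref{flexible} is $O(9^k)$. Its exponential growth comes only from treating the ideals of index $2$ and $3$ one at a time in the proof of Theorem~\ref{global}. Even without them, patching would cost a factor $\dim P+1$. In the operator norm this dependence disappears, which suggests the following:

\begin{Question}
Does Theorem~\ref{flexible} hold for all commutative rings, with a constant depending only on $n$?
\end{Question}

\end{document}
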